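\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newcommand{\cam}{\widetilde{X}}
\newcommand{\hig}{\mathcal{H}iggs}
\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Vin}{\mathrm{Vin}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
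\newcommand{\cL}{\mathcal{L}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}

\begin{document}
\title{Autoduality of multiplicative and elliptic Hitchin fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Langlands duality for Hitchin fibers}
Let $X$ be a smooth connected projective curve over $\C$, and let $G$ and $\check G$ be Langlands dual groups. Their Hitchin fibers with a given cameral cover $\cam$ are expected to have equivalent derived categories:
\begin{equation}\label{conj}
\QCoh(\hig_G(\cam))\simeq\QCoh(\hig_{\check G}(\cam)).
\end{equation}
The Hitchin fibration has a multiplicative version, in which the Higgs field takes values in the group \cite{HM,FN}. It also has an elliptic version, in which the field takes values in the stack of semistable bundles on an elliptic curve \cite{DG}. In the multiplicative setting, \eqref{conj} is the classical limit of a Langlands duality proposed by Elliott and Pestun \cite{EP}.

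Duality of the generic fibers is due to Donagi--Pantev and Chen--Zhu \cite{DP,CZ2}, and to Gallego \cite{Ga} in the multiplicative case. For singular fibers, the basic result is Arinkin's autoduality of compactified Jacobians of planar curves \cite{Ar2}. It underlies the work on type $A$ in \cite{FHR,La,To} and on Pryms of double covers in \cite{Yu}. For other groups, Arinkin--Fedorov \cite{AF} and Li \cite{Li} construct a fully faithful functor out of the regular part of an ordinary Hitchin fiber.

We prove \eqref{conj} for multiplicative and elliptic Hitchin fibers of simply laced groups, when $\cam$ is integral with arbitrary singularities. From now on $G$ is simple and simply connected of type $A_n$ $(n\geq2)$, $D_n$ or $E_n$. We write $Z$ for its center and $\Lambda$ for its coroot lattice, so that $\check G=G/Z$. We consider three kinds of Hitchin fibers.

\smallskip
(M) Let $\Vin$ be the Vinberg monoid of $G$, see \cite{Chi}. Its quotient by conjugation is an affine space, with coordinates $\alpha_j$ (the abelianization) and $a_j$ (the fundamental traces). Fix a divisor $D=\sum\lambda_z z$ on $X$ with dominant $\lambda_z\in\Lambda$, and twist $\Vin$ by $O(D)$ through its center. Let $\alpha_j$ be the canonical section of $O(\langle\alpha_j,D\rangle)$. A point $a$ of the Hitchin base is a tuple of sections $a_j$ of $O(\langle\omega_j,D\rangle)$. The two Hitchin fibers classify $G$-bundles, respectively $\check G$-bundles, with a section of the associated bundle of monoids lying over $a$. We assume that $a$ is \emph{nondegenerate at the poles}: $a_j(z)\neq0$ whenever $\langle\alpha_j,\lambda_z\rangle>0$.

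(E) Let $E$ be an elliptic curve and $G_E$ the stack of semistable $G$-bundles on it. Let $a$ be a map from $X$ to the moduli space $(E\otimes\Lambda)/W$ of $G_E$. The Hitchin fiber of $G$ classifies lifts of $a$ to $G_E$, that is, fiberwise semistable $G$-bundles on $X\times E$ with invariant $a$. That of $\check G$ classifies lifts to the rigidification of $G_E$ by $Z$. We assume that $a$ avoids the singular points of $(E\otimes\Lambda)/W$.

(A) The ordinary Hitchin fibers, with values in a line bundle of any degree.

\begin{theorem}\label{thm:examples}
Let $X$ have any genus. In each of the cases (M), (E) and (A), the equivalence \eqref{conj} holds whenever the cameral curve is integral. It preserves bounded coherent complexes.
\end{theorem}

We do not treat groups that are not simply laced, degenerate poles, or reducible cameral curves.

\subsection{Summary of the article}
The natural families containing the fibers (M) and (E) need not be smooth or symplectic. Moreover their cameral curves can have inertia groups such as $W(D_8)\subset W(E_8)$, which never occur for ordinary Higgs bundles. We therefore work with all $W$-covers that are locally modeled on a reflection subgroup. To each such cover we attach a stack $\hig_G(\cam)$ that compactifies its Prym variety. Theorem~\ref{thm:examples} follows from the next result.

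\begin{theorem}\label{thm:main}
Let $\cam\to X$ be an integral cameral cover in the sense of Definition~\ref{def:cam}. Let $M$ be the moduli space of $\hig_G(\cam)$, and put $\Gamma=H^1(X,Z)$.
\begin{enumerate}
\item $M$ is an integral, proper, local complete intersection algebraic space, and $[M/\Gamma]$ is a connected component of $\hig_{\check G}(\cam)$.
\item There is a maximal Cohen--Macaulay Poincar\'e sheaf $\cP$ of rank one on $M\times[M/\Gamma]$, flat over both factors.
\item $\cP$ induces an equivalence $\QCoh(M)\simeq\QCoh([M/\Gamma])$ preserving bounded coherent complexes, and \eqref{conj} holds.
\end{enumerate}
The sheaf $\cP$ and the equivalence it induces exist in arbitrary families of integral cameral covers of $X$.
\end{theorem}

The sheaf $\cP$ is the reflexive extension of the Poincar\'e bundle over the space of all covers. Once it is known to be Cohen--Macaulay, (3) follows by Arinkin's method of estimating supports \cite{Ar1,Ar2}, which is also used in \cite{AF,Li}. We prove the Cohen--Macaulay property in two steps.

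First we show that it is local on $X$. The local divisor class of $\cP$ is a sum of terms, one for each simple factor of each inertia group. Every such term also occurs in an ordinary Hitchin system, for another group and on a curve of large genus.

Next we treat that Hitchin system by reduction modulo a large prime $p$. Twisted differential operators on $\mathrm{Bun}_G$ form an Azumaya algebra. We show that the Fourier transform of its splitting bundle is a sum of very negative line bundles, and this forces $\cP$ to be flat. Splitting a quantization in order to produce a vector bundle is an idea of Bezrukavnikov and Kaledin \cite{BK}, see also \cite{BFG}. Here it replaces Haiman's theorem, on which \cite{Ar2} depends. The splitting itself comes from \cite{BB,CZ1,CZ2}.

\subsection{Organization of the paper}
Section 2 defines the stacks $\hig_G(\cam)$ and identifies the examples. Section 3 compares their deformations with those of ordinary Higgs bundles. Section 4 constructs $\cP$ and proves the main theorems. Appendix A recalls the Deligne pairing, Appendix B treats nodal covers, and Appendix C contains the argument in characteristic $p$.

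\subsection{Notations}
Let $T\subset G$ be a maximal torus, with Lie algebra $\ft$ and Weyl group $W$. We embed $\Lambda$ in its dual $\Lambda^*$ by the form for which coroots have square $2$. Roots are primitive in both lattices. Hence $T^W=Z$, $(T/Z)^W=1$ and $\Lambda_W=0$.

The letter $H$ denotes a connected reductive subgroup of $G$ containing $T$, and $W_H$ is its Weyl group. Every reflection subgroup of $W$ is of this form. We write $\fh$ for the Lie algebra of the \emph{derived} group of $H$, and put $\ft_H=\ft\cap\fh$ and $\fc_H=\ft_H/W_H$.

The category $\QCoh$ is derived, $\mathcal F^*$ means $\mathcal{H}om(\mathcal F,O)$, and $\equiv$ is numerical equivalence. If a sheaf $J$ on $X$ is generically a torus, then $H^2(X,J)=0$ and $J$-torsors are generically trivial, by Tsen's theorem.

\section{Higgs bundles with a general cameral cover}

\subsection{Cameral covers and regular centralizers}
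\begin{definition}\label{def:cam}
A \emph{cameral cover} of a scheme $S$ is a finite flat map $\pi:\widetilde S\to S$, with an action of $W$ over $S$, which is \'etale locally the pullback of $W\times^{W_H}\ft_H\to\fc_H$ along a map $u:S\to\fc_H$. The group $H$ may vary. We call $u$, together with this identification, a \emph{chart}. It is \emph{centered} at $s$ if $u(s)=0$.
\end{definition}

Donagi and Gaitsgory \cite{DG} allow only $H=G$. Passing to a Levi subgroup of $H$ gives a chart centered at any given point.

Suppose a finite flat $W$-scheme over $S$ has a cameral fiber at $s$. Locally it equals $W\times^{W_H}S'$, and the $W_H$-equivariant embedding $S'_s\hookrightarrow\ft_H$ extends equivariantly to $S'$. This gives a map $u:S=S'/W_H\to\fc_H$ and a closed embedding $S'\to S\times_{\fc_H}\ft_H$. The latter is an isomorphism because the degrees agree. In the same way, charts lift along infinitesimal thickenings. So cameral covers form a smooth algebraic stack $\mathrm{Cov}$, with smooth atlas $\coprod_H\fc_H$.

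Put $J=\pi_*(T\times\widetilde S)^W$. Since coroots are primitive, $J$ is in each chart the pullback of the regular centralizer of $H$ \cite{DG}, \cite[\S2.4]{Ng}. For a chart $u$, put
$$\cX_u=S\times_{\fc_H}[\fh/H].$$
The Kostant section identifies its regular part with $BJ$.

\begin{proposition}\label{prop:stack}
\begin{enumerate}
\item The stacks $\cX_u$ glue canonically to a stack $\cX\to S$, compatibly with base change. It contains $\cX^{reg}=BJ$ and carries an action of $BJ$.
\item Suppose $S$ is covered by charts that are smooth maps. Let $\cX'\to S$ contain an open substack which is a gerbe banded by $J$. Suppose that $\cX'$ is \'etale locally isomorphic to $\cX$, compatibly with these gerbes and their bands. Then $\cX'$ and $\cX$ become isomorphic after pullback along any map $X\to S$ with reduced cameral curve.
\end{enumerate}
\end{proposition}

\begin{proof}
It is enough to glue over $\mathrm{Cov}$, so let $u_1,u_2$ be two smooth charts. The stacks $\cX_{u_i}$ are smooth with affine diagonal, and their irregular loci have codimension three. Thus the identification of their regular parts has at most one extension, and we only need to construct one locally.

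Passing to a Levi subgroup does not change $\cX_u$ \cite[Appendix B]{Li}. So we may assume that both charts are centered at the same point and have the same $H$. They come from two equivariant maps $v_1,v_2:S'\to\ft_H$. Let $p_i$ be basic invariants of $\fh$. Their gradients restrict to a basis of the $\C[\fc_H]$-module of equivariant maps $\ft_H\to\ft_H$. Hence $v_2=\sum f_i\nabla p_i(v_1)$ with $f_i\in O_S$. The $H$-equivariant map $\sum f_i\nabla p_i$ sends $u_1^*\fh$ to $u_2^*\fh$. It is inverse to the map obtained by exchanging the charts, and it induces the identity on $J$. All three assertions may be checked on the dense regular semisimple locus, where they are clear. The two Kostant sections are locally isomorphic, so this gives the required extension. The actions of $BJ$ glue by the same uniqueness.

In (2), every automorphism of $BJ$ preserving the band is a twist by a $J$-torsor, so it extends uniquely to $\cX$. Therefore the band-preserving isomorphisms $\cX\to\cX'$ form a $J$-gerbe. Its pullback to $X$ is neutral.
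\end{proof}

For a cameral cover $\cam$ of $X$, let $\hig_G(\cam)$ be the stack of sections of $\cX$. Let $\hig_{\check G}(\cam)$ be the stack of sections of the rigidification of $\cX$ by $Z$.

\subsection{Multiplicative and elliptic Higgs bundles}
\begin{proposition}\label{prop:examples}
In the cases (M), (E) and (A), the cameral curve is a cameral cover, and if it is reduced the two Hitchin fibers are isomorphic to $\hig_G(\cam)$ and $\hig_{\check G}(\cam)$.
\end{proposition}

\begin{proof}
We check the hypothesis of Proposition~\ref{prop:stack}(2), which is clear in case (A). In the other cases we have a stack $\cX'$ with good moduli space $S$. We also have a normal $W$-cover $\widetilde S$, which generically parametrizes the identifications of the stabilizer with $T$ by conjugation in $G$. It suffices to show that at each closed point $\cX'$ is smooth, the stabilizer is one of the groups $H$, and the tangent space is $\fh$ plus a trivial representation. Indeed, the slice theorem \cite{AHR} then identifies $\cX'$ locally with $\cX_u$ for a smooth map $u$. The covers and the bands agree generically, hence everywhere by normality.

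In case (E), a closed point is the bundle induced from some $t\in E\otimes\Lambda$. The identity component of its automorphism group is the group $H$ whose roots are those vanishing at $t$. The component group is $W_t/W_H$, where $W_t$ is the stabilizer of $t$, and the tangent space is $\Lie H$ \cite{LN,FGL}. If $(E\otimes\Lambda)/W$ is smooth at $t$, then $W_t$ is generated by reflections. As coroots are primitive, this gives $W_t=W_H$.

In case (M), let $S$ be the open set where $(\alpha_j,a_j)\neq(0,0)$ for all $j$. The twist by $O(D)$ is locally trivial and can be ignored. The unit group of $\Vin$ is $(T\times G)/Z$, and every closed orbit meets the closure of its maximal torus. Such an orbit therefore contains a point $x=t\cdot\lim_{s\to0}(\lambda(s),\mu(s))$, where $t$ is in that torus and $\mu\leq\lambda$ are dominant. If $x$ lies over $S$, then $\langle\omega_j,\lambda-\mu\rangle=0$ whenever $\langle\alpha_j,\lambda\rangle>0$. Hence $(\lambda-\mu,\lambda)=0$. Since also $(\lambda-\mu,\mu)\geq0$, we get $\mu=\lambda$.

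So $x$ is in the nondegenerate locus of $\Vin$, which is smooth over the abelianization and whose fibers are $G\times G$-orbits \cite[\S2]{Chi}. The stabilizer of $x$ under conjugation is the centralizer $H$ of $t$ in the Levi subgroup defined by $\lambda$. It is connected by Steinberg's theorem. As a representation of $H$, the space $T_x\Vin$ is $\Lie G$ plus a trivial representation. So the normal space to the orbit has the required form.
\end{proof}

\subsection{The Hitchin fibration over the space of covers}
Let $B$ be the stack of integral cameral covers of $X$. Both $B$ and the stack of sections of $\cX$ over it are algebraic and locally of finite type \cite{HR}.

\begin{lemma}\label{lem:basic}
Let $\cam$ be integral.
\begin{enumerate}
\item Every point of $\hig_G(\cam)$ has automorphism group $Z$.
\item The stack of $J$-torsors on $X$ is connected, and $\hig_G(\cam)$ is quasi-compact.
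\item The stack of sections of $\cX$ satisfies both parts of the valuative criterion of properness over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An automorphism is generically a section of $J$, that is, an equivariant rational map $\cam\to T$. Its eigenvalues in any representation of a local group $H$ are integral. So it is regular on the normalization of $\cam$. Thus it is constant and lies in $T^W=Z$.

(2) The exponential map $\Lie J\to J$ has kernel $\underline\Lambda=(\pi_*\Lambda)^W$, and its cokernel has finite support. Since $H^2(X,\underline\Lambda)=\Lambda_W=0$, the group $H^1(X,J)$ is connected. After twisting by a $J$-torsor, any section of $\cX$ agrees with the Kostant section away from the branch points. It then comes from a product of affine Springer fibers of the local groups $H$. These are of finite type modulo the loop group of $J$ \cite{KL}.

(3) Let $R$ be a discrete valuation ring over $B$, and let $\eta$ be the generic point of the special fiber of $X_R$. At $\eta$, an isomorphism between the generic fibers of two sections has a valuation in $\Lambda$. This valuation is $W$-invariant because the special cameral curve is integral, so it is zero. Hence the isomorphism extends over $\eta$, and then everywhere by Hartogs' theorem.

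After a finite extension of $R$, a section on the generic fiber is generically isomorphic to the Kostant section. So it extends to the complement of finitely many closed points of $X_R$. It extends across these because $H$-bundles on a punctured regular surface extend, and so do sections of the associated vector bundles.
\end{proof}

Rigidifying by $Z$ gives a separated representable map $f:M\to B$. The everywhere regular sections form an open smooth group $P\subset M$ over $B$, with connected fibers and unit $e$. It acts on $M$. We put $\Sigma=M\setminus P$ and $d=\dim P_b$. The group $\Gamma=H^1(X,Z)$ embeds in every $P_b$, because $(T/Z)^W=1$.

The map $\pi^*J\to T$ attaches to a section $m$ a $T$-bundle $\mathcal E(m)$, defined on the part of $\cam$ where $m$ is regular. Let $\cam^n$ be the normalization of $\cam$. The resulting homomorphism $P_b\to\mathrm{Jac}(\cam^n)\otimes\Lambda$ has affine kernel. Its dimension $\delta(b)$ is a sum of local invariants $\delta_x$ \cite[\S\S4.8--4.9]{Ng}.

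\section{Comparison with ordinary Hitchin fibrations}

\subsection{Germs}
Let $y$ be a closed point of $B$, of $M$, or of $Y=M\times_BM$, and let $b$ be its image in $B$. Its \emph{germ} $y_x$ at a branch point $x$ is its restriction to the formal disc at $x$. In a centered chart, this consists of an arc $u\in\fc_H[[t]]$ and zero, one or two lifts of $u$ to $\fh[[t]]$. When $\fh=\mathfrak{sl}_2$, we call $x$ \emph{simple} if $u$ vanishes to order one, and a \emph{node} if it vanishes to order two. At a simple point every section is regular.

The deformation functor $\Def(y_x)$ has finite-dimensional tangent space, because the germ is rigid on the punctured disc. So it has a hull. Write $\fh=\bigoplus\fh_j$ with $\fh_j$ simple. Since charts lift, $\Def(y_x)$ is the product of the deformation functors of the components in the $\fh_j$. We call these components the \emph{factors} of the germ. Their deformation functors do not depend on $G$.

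\begin{lemma}\label{lem:def}
We have $\Def(b)=\prod_x\Def(b_x)$, and $B$ is a smooth Deligne--Mumford stack. The map $\Def(y)\to\prod_x\Def(y_x)$ is formally smooth.
\end{lemma}

\begin{proof}
\'Etale covers deform uniquely, and charts lift. This gives the first two statements. Away from the branch points, sections of $\cX$ are $J$-torsors. On an affine curve or a punctured disc, these lift along a small extension, uniquely up to isomorphism. So any lifts of the germs can be glued to a global lift, as in \cite[Appendix B]{Li}.
\end{proof}

We pass to \'etale charts of $B$ without further mention. The locus $B^\circ$ of covers with only simple branch points is open and dense.

\subsection{Realization of germs}
\begin{proposition}\label{prop:model}
Fix a factor of a germ of $y$. Let $G_0$ be the simply connected group with Lie algebra $\fh_j$, except that $G_0=\mathrm{SL}_3$ if $\fh_j=\mathfrak{sl}_2$. Let $L$ be either a line bundle of large even degree on a curve $X_0$, or the canonical bundle of a curve $X_0$ of large genus. Then there is a point $a$ of the Hitchin base $A$ of $(G_0,X_0,L)$, and a point $y_j$ over it, with the following properties.
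\begin{enumerate}
\item The cameral curve of $a$ is integral, and all its branch points other than one point $x_0$ are simple.
\item The germ of $y_j$ at $x_0$ is the given factor.
\item The formal neighborhoods of $a$ and of $y_j$, in the family over $A$, are formally smooth over the deformation functors of their germs at $x_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The germ of a cameral cover is determined up to isomorphism by a finite jet of a chart \cite[\S3.5]{Ng}. The jets of some finite order also surject onto its deformation space. Let $A_0\subset A$ be the affine subspace with the prescribed jet at $x_0$. By positivity, $A$ surjects onto the jets at $x_0$, and $A_0$ surjects onto the first order jets at any two other points. So a general $a\in A_0$ has only simple branch points off $x_0$.

Consider the fiber square over $A_0$ of the family of cameral curves over $X_0\setminus x_0$. It is finite and flat over $(X_0\setminus x_0)^2\times A_0$. Off the diagonal, it is an affine space bundle over an open subset of $\mathrm{Tot}(\ft_{G_0}\otimes L)^2$. Hence it is irreducible, and the general cameral curve is integral.

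Transport the given local sections to $x_0$ by Proposition~\ref{prop:stack}, and glue them to the Kostant section on $X_0\setminus x_0$. This gives $y_j$. Property (3) follows from Lemma~\ref{lem:def}.
\end{proof}

Taking a fiber product over the hulls gives the following.

\begin{corollary}\label{cor:common}
Let $j$ run over all factors of all germs of $y$. There is a complete local ring which is formally smooth over both $\widehat O_y$ and $\widehat\bigotimes_j\widehat O_{y_j}$, and over which the two families of factors are isomorphic.
\end{corollary}

\begin{proposition}\label{prop:geom}
\begin{enumerate}
\item $M$ is smooth. The map $f$ is flat and proper, and its fibers are integral local complete intersections. The sheaf $\omega_f$ is pulled back from $B$.
\item Every scheme point $b$ of $B$ has codimension at least $\delta(b)$. If equality holds, each branch point of $b$ is simple or a node.
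\end{enumerate}
\end{proposition}

\begin{proof}
(1) When $L$ has large degree, the total space of the Hitchin fibration is smooth, the fibration is flat, and the regular part is dense in each fiber \cite[\S\S4.14, 4.16]{Ng}. By Proposition~\ref{prop:model} these properties pass to the hulls, and by Lemma~\ref{lem:def} they pass to $f$. So the fibers are integral local complete intersections. As $\Sigma$ has codimension at least two, $\omega_f$ is determined by its restriction to the group $P$.

By Lemma~\ref{lem:basic}, each fiber $M_b$ is proper. Choose a quasi-compact open neighborhood of $M_b$ and compactify it over $B$. The compactification has connected fibers, since $B$ is normal and the generic fiber is geometrically irreducible. Its fiber over $b$ therefore equals $M_b$. So the neighborhood is proper over $B$ near $b$, and there it equals $M$.

(2) Consider an arc $u\in\fc_H[[t]]$ with monodromy $w$. By \cite{GKM}, its root valuation stratum has codimension $\delta_x+\epsilon_x$. Here $\epsilon_x$ is the rank of $1-w$, plus the codimension of the corresponding stratum in the $w$-twisted form of $\ft_H[[t]]$. At a branch point $\epsilon_x\geq1$, with equality only for simple points and nodes. Apply this at a general closed point of the closure of $b$, allowing each branch point to move. By Lemma~\ref{lem:def}, $b$ has codimension at least $\sum_x(\delta_x+\epsilon_x-1)$.
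\end{proof}

Let $B^1\subset B$ be the open set of covers which either have $\delta=0$, or have one node and otherwise simple branch points. Its complement has codimension at least two.

By a \emph{classical family} we mean the Hitchin fibration of Proposition~\ref{prop:model} with $L=\omega_{X_0}$, rigidified and restricted to a small neighborhood of $a$. By property (3) there, the conclusions of Proposition~\ref{prop:geom} hold for it.

\section{The Poincar\'e sheaf}

\subsection{Construction and local structure}
Everything in this subsection applies both to $B$ and to classical families. The form on $\Lambda$ and the Deligne pairing on $\cam$ give a symmetric biextension $\mathcal D=\langle\mathcal E(m_1),\mathcal E(m_2)\rangle$ on $P\times_BP$.

\begin{lemma}\label{lem:generic}
Over $B^\circ$, the biextension $\mathcal D^{-1}$ has a unique $|W|$-th root. This root identifies $P/\Gamma$ with the dual abelian scheme of $P$.
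\end{lemma}

\begin{proof}
We argue topologically, as in \cite{DP}. For $b\in B^\circ$ the group $J$ has connected fibers. So the lattice of $P_b$ is $H^1(X,\underline\Lambda)$ modulo torsion. Put $\underline\Lambda^*=(\pi_*\Lambda^*)^W$. The coinvariants of a reflection on $\Lambda$ are torsion free, so $\underline\Lambda[1]$ and $\underline\Lambda^*[1]$ are Verdier dual over $\mathbb Z$. Since $H^2(X,\underline\Lambda)=0$, the lattice of the dual abelian variety is $H^1(X,\underline\Lambda^*)$. The exact sequence
$$0\to\underline\Lambda\to\underline\Lambda^*\to Z\to0$$
shows that the natural map between the two lattices has cokernel $\Gamma$. Finally, $\mathcal D$ corresponds to the cup product on $\cam$, which is $|W|$ times the cup product on $X$.
\end{proof}

The space $Y=M\times_BM$ is a local complete intersection. It is smooth outside $\Sigma\times_B\Sigma$, which has codimension at least three, and its fibers over $B$ are integral. So the root in Lemma~\ref{lem:generic} has a unique extension to a reflexive sheaf of rank one on $Y$, rigidified along $(e,e)$. We call this extension the \emph{Poincar\'e sheaf} $\cP$. Its restriction to $\{m\}\times M_b$ is denoted by $\cP_m$.

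Uniqueness has the following consequences. The sheaf $\cP$ is symmetric, and it is $\Gamma$-equivariant in each variable. It is invertible off $\Sigma\times_B\Sigma$, and $\cP^{|W|}\simeq\mathcal D^{-1}$ on $P\times_BP$. On $P\times_BM\times_BM$ there is an isomorphism
\begin{equation}\label{mult}
(\mathrm{act}\times\mathrm{id})^*\cP\simeq p_{13}^*\cP\otimes p_{23}^*\cP,
\end{equation}
compatible with the commutative group law.

\begin{proposition}\label{prop:local}
Let $y\in Y$ be a closed point. Over the ring of Corollary~\ref{cor:common}, the pullback of $\cP$ is isomorphic to the pullback of the external product of the Poincar\'e sheaves at the points $y_j$.
\end{proposition}

\begin{proof}
Put $S=\widehat O_{Y,y}$, and let $m_1,m_2$ be the two universal sections. At a branch point $x$, the formal cameral cover over $S$ is $W\times^{W_H}\prod_j\cam_j$. Here the product is fibered over the disc, and $\cam_j$ is the cover of the factor $\fh_j$, with Weyl group $W_j$. Let $\Lambda_j$ be the coroot lattice of $\fh_j$. On $\prod_j\cam_j$, the bundle $\mathcal E(m_i)$ is induced from bundles $\mathcal E_{ij}$ for the tori $\Lambda_j\otimes\Gm$, defined on the regular loci in the $\cam_j$. Let
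$$q_j=\langle\mathcal E_{1j},\mathcal E_{2j}\rangle\in\Cl(S)$$
be the local pairing of Appendix A. It depends only on the family of $j$-th factors. The lattices $\Lambda_j$ are mutually orthogonal, so Lemma~\ref{lem:deligne} gives
\begin{equation}\label{localclass}
|W|\,[\cP]=-\sum_j\frac{|W|}{|W_j|}\,q_j\qquad\text{in }\Cl(S).
\end{equation}
The sum runs over all factors of all germs. Applied to the point $y_j$, the same formula shows that $-q_j/|W_j|$ is rationally the class of the Poincar\'e sheaf at $y_j$. So the two sheaves in the proposition have the same class up to torsion.

The ring in question is a complete local complete intersection, regular in codimension two. Its regular locus is simply connected by purity \cite[X.3.4]{SGA2}. A class of order $n$ would give a connected $\mu_n$-torsor on that locus. Hence the class group is torsion free.
\end{proof}

In Appendix B we deduce from \eqref{localclass} that $\cP$ is Cohen--Macaulay over every cover whose branch points are simple or nodes. It is therefore Cohen--Macaulay over $B^1$.

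\subsection{Cohomology of the Poincar\'e sheaf}
For $m\in M_b$, the isomorphism \eqref{mult} makes $\cP_m|_{P_b}$ a commutative extension of $P_b$ by $\Gm$. Let $\kappa(m)$ be its class.

\begin{lemma}\label{lem:kappa}
The stabilizers of $P_b$ on $M_b$ have dimension at most $\delta(b)$. A subvariety $F\subset M_b$ on which $\kappa$ is constant has dimension at most $\delta(b)$. If $F\subset\Sigma_b$, its dimension is at most $\delta(b)-1$.
\end{lemma}

\begin{proof}
We have $\kappa(gm)=\kappa(g)+\kappa(m)$ for $g\in P_b$. Let $\overline P_b$ be the image of $P_b$ in $\mathrm{Jac}(\cam^n)\otimes\Lambda$, and let $P_b^{\mathrm{aff}}$ be the kernel. The biextension $\mathcal D^{-1}$ is pulled back from a polarization of $\overline P_b$. An extension of $\overline P_b$ by $\Gm$ that splits over $P_b$ comes from a character of $P_b^{\mathrm{aff}}$. So the set $\{g:\kappa(g)=0\}$ lies in countably many cosets of $P_b^{\mathrm{aff}}$. This bounds the stabilizers. It also shows that the fibers of the action map $P_b\times F\to M_b$ have dimension at most $\delta(b)$, which gives the other bounds.
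\end{proof}

Let $U\subset B$ be an open set over which $\cP$ is Cohen--Macaulay. Since $M$ is smooth, $\cP$ and $\cP^*$ are flat over both factors there, with Cohen--Macaulay fibers. On $M\times_UM$ put
$$\cK=Rp_{13*}(p_{12}^*\cP^*\otimes p_{23}^*\cP)[d].$$
The group $\Gamma$ acts on $\cK$ through the middle factor.

\begin{proposition}\label{prop:conv}
Locally on $U$, the complex $\cK$ is the direct sum of the structure sheaves of the graphs of the elements of $\Gamma$. Its $\Gamma$-invariant part is the structure sheaf of the diagonal. Consequently $\cP$ induces an equivalence $\QCoh(M)\simeq\QCoh([M/\Gamma])$ over $U$, and after any base change of $U$.
\end{proposition}

\begin{proof}
Suppose $(m,m')\in\Supp\cK$. Then some group $H^i(M_b,\cP_m^*\otimes^L\cP_{m'})$ is nonzero. By \eqref{mult}, the commutative extension with class $\kappa(m')-\kappa(m)$ acts on this finite-dimensional space, and $\Gm$ acts with weight $\pm1$. An eigenvector splits the extension, so $\kappa(m)=\kappa(m')$. By Lemma~\ref{lem:kappa} and Proposition~\ref{prop:geom}(2), the support of $\cK$ has codimension at least $d$.

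The complex $\cK$ lies in degrees $\leq0$. By duality, $R\mathcal Hom(\cK,O)[d]$ is locally its transpose, so this also lies in degrees $\leq0$. Hence $\cK$ is a Cohen--Macaulay sheaf of codimension $d$ \cite[\S7]{Ar2}, and its support is symmetric. Its fiber at $(m,m')$ is dual to $\mathrm{Hom}(\cP_{m'},\cP_m)$. On the support there are thus nonzero maps in both directions. These sheaves are torsion free of rank one on a proper integral space, so
\begin{equation}\label{iso}
\cP_m\simeq\cP_{m'}\qquad\text{for }(m,m')\in\Supp\cK.
\end{equation}

Let $(m,m')$ be a general closed point of a component of $\Supp\cK$, lying over $b$. The component has dimension $\dim M$, so all our estimates are equalities. This has three consequences. Both $m$ and $m'$ lie in $P_b$. The image of the component in $U$ has codimension $\delta(b)$. The fiber of $\Supp\cK$ over $m$ has a component $F$ of dimension $\delta(b)$ through $m'$.

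Suppose $\delta(b)>0$. The set $F\cap P_b$ lies in a coset of $P_b^{\mathrm{aff}}$, while $F$ is proper. So $F$ contains a point $m''\in\Sigma_b$, and $\cP_{m''}$ is invertible by \eqref{iso}. But the branch points of $b$ are simple or nodes by Proposition~\ref{prop:geom}(2), so this contradicts Lemma~\ref{lem:node}. Hence every component of $\Supp\cK$ dominates a component of $U$.

Over $B^\circ$, Lemma~\ref{lem:generic} and Mukai's theorem \cite{Mu2} give the stated description of $\cK$. The isotypic summands for $\Gamma$ are the individual graphs. Over $U$ each isotypic summand is Cohen--Macaulay, so it is a line bundle on the corresponding smooth graph. This line bundle comes from $U$, because it does so generically and the fibers of $f$ are integral.

Let $\Phi$ be the functor defined by $\cP$, and let $\Psi$ be its right adjoint, whose kernel is locally $\cP^*[d]$. The kernel of $\Psi\Phi$ is the invariant part of $\cK$, so $\Phi$ is fully faithful. The kernel of $\Phi\Psi$ pulls back to $\cK$, so $\Psi$ is conservative. Therefore $\Phi$ is an equivalence. By flatness, these computations commute with base change.
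\end{proof}

\subsection{The Cohen--Macaulay property}
Let $f:M\to A$ be a classical family. We again write $G$ and $X$ for its group and curve, and we write $A^1$ for the preimage of $B^1$. Here $M$ is a smooth symplectic variety, and Hamiltonian vector fields identify $\Omega^1_A$ with $\Lie P$. The positive generator $\Theta$ of $\mathrm{Pic}(\mathrm{Bun}_G)$ is $f$-ample \cite{Fa}. The involution $\iota$ of $M$ is defined by applying the Chevalley involution and changing the sign of the Higgs field. Translation by $g\in P$ is denoted by $t_g$.

\begin{lemma}\label{lem:classical}
\begin{enumerate}
\item For $g\in P$ we have $\cP_g\simeq t_g^*\Theta\otimes\Theta^{-1}$.
\item Up to a translation, $\iota$ restricts to the inversion of $P$. In particular inversion extends to $M$, and $(-1\times\mathrm{id})^*\cP\simeq\cP^*$.
\item Over $A^1$ there is an isomorphism of algebras $\Omega_A^\bullet\simeq R^\bullet f_*O$, compatible with base change. It sends $d\phi$ to the contraction of the Atiyah class of $\Theta$ with the Hamiltonian vector field of $\phi$.
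\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove (1) on smooth fibers. Let $h$ be the Coxeter number, so that $\Theta^{-2h}$ is the determinant of cohomology of the adjoint bundle. Pulling the adjoint bundle back to $\cam$ multiplies the numerical class of this determinant by $|W|$. On $\cam$, the adjoint bundle is filtered by trivial bundles and fixed twists of the root bundles $\alpha(\mathcal E(m))$. Moreover $\sum_\alpha\alpha\otimes\alpha$ is $2h$ times our form. So the biextension attached to $\Theta^{-2h|W|}$ is $\mathcal D^{2h}$, which proves (1).

The map $\iota$ preserves $f$ and negates the symplectic form. So it acts by $-1$ on $\Lie P$, and (2) follows.

For $a\in A^1$, Proposition~\ref{prop:conv} identifies $\mathrm{Ext}^\bullet(\cP_e,\cP_e)=H^\bullet(M_a,O)$ with the exterior algebra of $T_eM_a=\Lie P_a$. In degree one the identification is the derivative of $g\mapsto\cP_g$. So (3) follows from (1). In degree one this description goes back to Hitchin \cite{Hi}.
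\end{proof}

\begin{proposition}\label{prop:flat}
In a classical family, $\cP$ and $\cP^*$ are flat over $M$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:classical}(2) it is enough to treat $\cP$. Spread out the data over a regular finitely generated ring $R\subset\C$, as in Appendix C. Consider the sheaves
$$\mathcal T\!or_i^{O_M}(\cP,k(m))\otimes\mathcal N$$
on the fibers of $p_1$. Here $m$ is any geometric point of $M_R$, and $\mathcal N$ is any numerically trivial line bundle on the fiber. Only finitely many $i$ occur, since $M_R$ is regular. These sheaves form a bounded family, by generic flatness and because $\mathrm{Pic}^\tau$ is of finite type \cite{Kl}. So there is an $n_0$ such that, for $n\geq n_0$, their twists by $\Theta^n$ are globally generated and have no higher cohomology. Invert all primes less than $n_0$ in $R$.

Let $m$ be a geometric point of characteristic $p>0$. Let $\cL\equiv\Theta^p$ be the line bundle given by Proposition~\ref{prop:charp} near $f(m)$. By the vanishing just stated, $\mathcal V=Rp_{1*}(\cP\otimes p_2^*\cL)$ is a sheaf, and
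$$\mathrm{Tor}_1(\mathcal V,k(m))=H^0\bigl(\mathcal T\!or_1^{O_M}(\cP,k(m))\otimes\cL\bigr).$$
The left side vanishes by Proposition~\ref{prop:charp}. By global generation, $\cP$ is flat over $m$. So $\cP_R$ is flat over $M_R$ at all closed points, and hence everywhere.
\end{proof}

\begin{theorem}\label{thm:CM}
The Poincar\'e sheaf is Cohen--Macaulay over all of $B$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:local} it suffices to treat a classical family. Suppose $z$ is a generic point of the locus where $\cP$ is not Cohen--Macaulay. Let $z_1\in\Sigma$ be its first projection, and let $a$ be its image in $A$. By Lemma~\ref{lem:node} and Proposition~\ref{prop:geom}(2), the point $a$ has codimension greater than $\delta(a)$. Therefore $c=\dim O_{M,z_1}$ is at least $\delta(a)+2$. The locus in question is invariant under the action of $P$ on the second factor. So Lemma~\ref{lem:kappa} gives
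$$n=\dim O_{Y,z}\leq c+\delta(a)\leq2c-2.$$

By Proposition~\ref{prop:flat}, both $\cP$ and $\cP^*$ have depth at least $c$ at $z$. They are Cohen--Macaulay on the punctured spectrum of the Gorenstein ring $O_{Y,z}$. Local duality therefore makes $H^i_z(\cP)$ dual to $H_z^{n+1-i}(\cP^*)$ for $2\leq i<n$. For such $i$, either $i<c$ or $n+1-i<c$. So $H_z^i(\cP)=0$ for all $i<n$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:examples}]
A point of $\hig_{\check G}(\cam)$ has an obstruction in $H^2(X,Z)$ to lifting to $\hig_G(\cam)$. When the obstruction vanishes, the lifts form a torsor under the stack of $Z$-torsors on $X$. So the unobstructed locus is $[M/\Gamma]$. Part (1) now follows from Proposition~\ref{prop:geom}, and part (2) from Theorem~\ref{thm:CM}. Proposition~\ref{prop:conv} gives the equivalence in (3), in all families. The equivalence and its inverse preserve bounded coherent complexes, because their kernels are flat over both factors.

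It remains to prove \eqref{conj}. The map $H^1(X,J/Z)\to H^2(X,Z)$ is surjective, since $H^2(X,J)=0$. Twisting by $J/Z$-torsors therefore shows that $\hig_{\check G}(\cam)$ consists of $|Z|$ copies of $[M/\Gamma]$. On the other side, $\hig_G(\cam)$ is a $Z$-gerbe over $M$. The fiber of $\mathcal E(m)$ at an unramified point of $\cam$ gives line bundles of every $Z$-weight on this gerbe. So its category is the product of $|Z|$ copies of $\QCoh(M)$. This proves Theorem~\ref{thm:main}. Theorem~\ref{thm:examples} follows by Proposition~\ref{prop:examples}.
\end{proof}

\appendix

\section{Review of the Deligne pairing}
\subsection{The local pairing}
Let $S$ be a complete normal local ring. Let $O$ be a complete normal local $S$-algebra, flat with reduced one-dimensional closed fiber. We consider reflexive $O$-modules of rank one that are invertible at the generic points of the closed fiber, and also over the complement of a subset of codimension two in $\Spec S$. By prime avoidance, two such modules are represented by divisors $D_1,D_2$ that are finite over $S$ and have no common component. We define their pairing to be the class in $\Cl(S)$ of the direct image of the cycle $D_1\cdot D_2$.

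If $D_1=\mathrm{div}(\phi)$, this direct image is the divisor of the norm of $\phi|_{D_2}$. So the pairing is well defined, symmetric and bilinear. It commutes with formally smooth extension of $S$. By the projection formula, a finite flat extension of $O$ multiplies it by the degree. A bilinear form on a lattice extends it to bundles for the corresponding torus.

\begin{lemma}\label{lem:deligne}
Let $C\to\Spec S$ be a flat projective family of reduced curves with smooth generic fiber. Let $L_1,L_2$ be line bundles on the complement of a closed subset which is finite over $S$ and whose image has codimension at least two. Then the class of the Deligne pairing $\langle L_1,L_2\rangle$ in $\Cl(S)$ is the sum of the local pairings at the closed points of $C$.
\end{lemma}

\begin{proof}
Choose rational sections of the $L_i$ that generate at the generic points of the closed fiber and whose divisors $D_i$ have no common component. They define a rational section of the Deligne pairing, with divisor the direct image of $D_1\cdot D_2$. The $D_i$ are finite over the complete ring $S$, so they decompose according to their closed points.
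\end{proof}

\section{Nodal cameral covers}
\subsection{The Poincar\'e sheaf at a node}
\begin{lemma}\label{lem:node}
Suppose every branch point of $b$ is simple or a node. Then $\cP$ is Cohen--Macaulay along the fiber over $b$. For $m\in\Sigma_b$, it is not invertible at $(m,m)$.
\end{lemma}

\begin{proof}
Only nodes at which both sections are irregular contribute to \eqref{localclass}. An irregular section at a node is conjugate to $\mathrm{diag}(t,-t)$. Up to a translation of $t$, a versal deformation of a pair of such sections is
$$\varphi_i=\begin{pmatrix}t&x_i\\y_i&-t\end{pmatrix},\qquad x_1y_1=x_2y_2.$$
The cover is $(v-t)(v+t)=x_1y_1$. The dual of the eigenline of $\varphi_i$ is represented by the divisor $D_i=\{v-t=x_i,\ v+t=y_i\}$. The direct image of $D_1\cdot D_2$ is the plane $\Pi=\{x_1=x_2,\ y_1=y_2\}$ in the quadric cone. A coroot has square $2$, so $q_j=2[\Pi]$.

The class group is torsion free. So by \eqref{localclass}, $\cP$ is formally locally a smooth pullback of the external product of the ideals of these planes. The ideal of $\Pi$ is maximal Cohen--Macaulay and is not free at the vertex.
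\end{proof}

\subsection{Fibers with one node}\label{ss:onenode}
Consider a classical family and a point $a\in A^1$ with a node. The fiber $M_a$ is described in \cite[Appendix B]{Li}, by an argument that uses only the cameral cover. The group $P_a$ is an extension of an abelian variety by $\Gm$, and $\Sigma_a$ is a torsor under that abelian variety. The normalization $\nu:\widetilde M_a\to M_a$ is a $\mathbf P^1$-bundle
$$\rho:\widetilde M_a=\mathbf P^1\times^{\Gm}P_a\to\Sigma_a.$$
The map $\nu$ glues the two invariant sections $\Sigma_0,\Sigma_\infty$ by a translation. We call the fibers of $\rho$ \emph{rulings}.

\begin{lemma}\label{lem:ruling}
\begin{enumerate}
\item For $m\in\Sigma_a$ we have $\cP_m=\nu_*\mathcal N_m$, where $\mathcal N_m$ is a $P_a$-invariant line bundle of degree $-1$ on the rulings.
\item A ruling is immersed in $M$, and its conormal bundle is globally generated.
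\end{enumerate}
\end{lemma}

\begin{proof}
The local computation above shows that $\cP_m=\nu_*\mathcal N_m$ for a line bundle $\mathcal N_m$. It is invariant by \eqref{mult}, so $\mathcal N_m\equiv l\Sigma_0$ for some $l$. By flatness, $\cP_m$ has the same Hilbert polynomial as $O_{M_a}$. This is also the Hilbert polynomial of $O_{\widetilde M_a}(-\Sigma_0)$, so $l=-1$.

Near $\Sigma_a$, the map $f$ is the product of $(x,y)\mapsto xy$ with a smooth map. So the conormal bundle of $\widetilde M_a$ is an extension of $O(\Sigma_0+\Sigma_\infty)$ by a trivial bundle. The conormal bundle of a ruling is therefore filtered by $O(2)$ and copies of $O$.
\end{proof}

\section{A vector bundle in characteristic $p$}
\subsection{The statement}
Let $f:M\to A$ be a classical family. Let $N$ be the moduli space of stable $G$-bundles with automorphism group $Z$. It is smooth of dimension $d$, and $\omega_N=\Theta^{-2h}$. Since the genus is large, the open set $M^s=M\cap T^*N$ has complement of codimension at least two in $M$ \cite[II.6]{Fa}.

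Choose a model of $G$, $X$, $f$, $P$, $\Theta$ and $\cP$ over a finitely generated ring $R\subset\C$. After localizing $R$, we may assume that $|W|$ is invertible and that $\cP$ is $R$-flat with reflexive fibers. We may also assume that the following remain true on all geometric fibers: the facts just stated, Proposition~\ref{prop:geom}(1), the identity \eqref{mult}, the formula for $\cK$ over $A^1$, Lemma~\ref{lem:classical}, and Subsection~\ref{ss:onenode}.

Fix a geometric point $\Spec k\to\Spec R$ of characteristic $p>0$, and work over $k$.

\begin{proposition}\label{prop:charp}
Let $b\in A(k)$. There are an algebraically closed extension $k'$ of $k$, a connected \'etale neighborhood $A'$ of $b$ in $A_{k'}$, and a line bundle $\cL$ on $M_{A'}$, such that $\cL\equiv\Theta^p$ on every fiber and $p_{1*}(\cP\otimes p_2^*\cL)$ is locally free.
\end{proposition}

\subsection{Splitting differential operators}
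\begin{lemma}\label{lem:V}
For suitable $k'$ and $A'$, there is a vector bundle $V$ of rank $p^d$ on $M_{A'}$ with the following properties. Here $a$ is any geometric point over a point of codimension at most one in $A'$.
\begin{enumerate}
\item The algebra $\End V$ is $\Gamma$-equivariant.
\item On the generic fiber, $c_1(V)\equiv p^{d-1}\Theta$.
\item $h^0(M_a,\End V)=1$ and $h^1(M_a,\End V)\leq d$.
\item If $a$ is nodal, then $H^1(C,\End V)=0$ for every ruling $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We identify varieties over $k$ with their Frobenius twists, and write $\Fr$ for the Frobenius map. On $N$, let $\cA_0$ and $\cA_1$ be the Rees algebras of crystalline differential operators on $\Theta^{-h}$ and $\Theta^{1-h}$. Let $\mathcal B$ be the Rees bimodule of operators from the first bundle to the second. We denote the Rees parameter by $\hbar$. Through the $p$-curvature, these are vector bundles of rank $p^{2d}$ on $M^s\times\mathbb A^1$. The algebras are Azumaya where $\hbar\neq0$ \cite{BB}. At $\hbar=0$ the three sheaves become $\Fr_*O$, $\Fr_*O$ and $\Fr_*\Theta$.

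\emph{Extension to $M$.} These vector bundles extend to a neighborhood of $M\times\{0\}$ by Hamiltonian reduction, as in \cite[\S4]{BFG}. To see this, present a large quasi-compact open subset of $\mathrm{Bun}_G$ as $[N'/K]$, with $N'$ a smooth variety and $K$ a connected affine group. Let $M'\subset T^*N'$ be the part of the zero fiber of the moment map that lies over $A$. The stabilizers on $M'$ equal $Z$. So the moment map is smooth along $M'$, and the Frobenius kernel $K_1$ acts freely there.

The quotient of the Rees module on $N'$ by the left submodule generated by $\Lie K$ is therefore flat over $\mathbb A^1$ near $\hbar=0$. At $\hbar=0$ it is the Frobenius direct image of a line bundle on $M'$, and has no higher $K_1$-cohomology. So near $\hbar=0$ its $K_1$-invariants form a vector bundle. This bundle descends to the desired extension. All algebra structures and symmetries extend from $M^s$ by Hartogs' theorem, and so does the Azumaya property.

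\emph{Splitting.} Let $k'$ be an algebraic closure of $k(\hbar)$. Over $k'$ we can rescale $\hbar$ to $1$, and $\cA_0$ is Morita equivalent to untwisted differential operators. We use two results of Chen and Zhu. The stack $\check{\mathcal H}$ of regular $\check G$-local systems is a torsor under a smooth Picard stack over the \emph{whole} Hitchin base \cite[Theorem 1.1]{CZ1}. Over the locus of simply branched covers, $\check{\mathcal H}$ is the stack of multiplicative splittings of the gerbe of differential operators \cite[\S1.2]{CZ2}.

Choose a section of $\check{\mathcal H}$ over an \'etale neighborhood $A'$ of $b$. It splits $\cA_0$ on the generic fiber of the stack of Higgs bundles. That stack is a $Z$-gerbe over $M$, and $p\nmid|Z|$. So the Brauer class of $\cA_0$ vanishes at the generic point of the regular scheme $M_{A'}$, and hence everywhere. Thus
$$\cA_0=\End V_0,\qquad\mathcal B=V\otimes V_0^*,\qquad\cA_1=\End V$$
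for vector bundles $V_0,V$ of rank $p^d$.

\emph{Proof of (1) and (2).} The group $\Gamma$ acts on $N$ and preserves the isomorphism class of $\Theta$. This gives (1). Transposition of operators on $\omega_N^{1/2}$, combined with the Chevalley involution, gives $\iota^*\cA_0\simeq\cA_0^{op}$. So $\iota^*V_0\simeq V_0^*\otimes\mathcal N$ for a line bundle $\mathcal N$. On the generic fiber $\iota$ acts trivially on the N\'eron--Severi group, and hence $2c_1(V_0)\equiv p^d\mathcal N$. As $p$ is odd, we can twist $V_0$ and $V$ by a line bundle so that $c_1(V_0)\equiv0$. Since $\omega_M$ is trivial, $c_1(\mathcal B)\equiv c_1(\Fr_*\Theta)\equiv p^{2d-1}\Theta$. This gives (2).

\emph{Proof of (3).} By Lemma~\ref{lem:classical}(3), the restriction of $Rf_*\cA_1$ to $A^1\times\{0\}$ has locally free cohomology $\Fr_*\Omega^\bullet_A$. So at any point of $A^1\times\{0\}$, a minimal free complex for $Rf_*\cA_1$ has differential of the form $\hbar\partial$. The reduction of $\partial$ modulo $\hbar$ is the Bockstein map $\beta$. It is a derivation of $\Omega_A^\bullet$, and $\beta^2=0$.

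The algebra $\cA_0$ has an anti-involution which negates $\hbar$ and is the identity modulo $\hbar$. Its invariants give a canonical lift of functions to $\cA_0/\hbar^2$. Now $\cA_1$ is glued from $\cA_0$ by conjugation with the transition functions $\theta_{ij}$ of $\Theta$. So for $\phi\in O_A$, the class $\beta(\phi)$ is represented on $M^s$ by $\pm\{\phi,\theta_{ij}\}/\theta_{ij}$. Restriction to $M^s$ is injective on $H^1(O)$. By Lemma~\ref{lem:classical}(3), $\beta(\phi)=\pm d\phi$. It follows that $\beta$ is, up to sign, the de Rham differential.

By the Cartier isomorphism, the cohomology of $\beta$ in degree $i$ is locally free of rank $\binom di$. By semicontinuity, $h^i(M_a,\cA_1)\leq\binom di$ at all points with $\hbar\neq0$ in a neighborhood of $A^1\times\{0\}$. A divisor through $(b,0)$ in $A\times\mathbb A^1$ must meet $A^1\times\{0\}$. So the complement of that neighborhood has codimension at least two near $(b,0)$. After shrinking $A'$, this gives (3).

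\emph{Proof of (4).} A nodal $a$ lies over the generic point of $D\times\mathbb A^1$, for a component $D$ of the nodal locus. By semicontinuity it suffices to show that $H^1(C,\Fr_*O|_C)=0$ for rulings over $k$. This group is $H^1$ of the structure sheaf of the Frobenius neighborhood of $C$. That sheaf is filtered by quotients of symmetric powers of the conormal bundle, so Lemma~\ref{lem:ruling}(2) applies.
\end{proof}

\subsection{The Fourier transform of $V$}
\begin{lemma}\label{lem:IT}
For $a$ as in Lemma~\ref{lem:V} and $m\in M_a$, we have $H^i(M_a,V\otimes\cP_m)=0$ for $i>0$. If $M_a$ is smooth, then $V|_{M_a}$ is semi-homogeneous.
\end{lemma}

\begin{proof}
We write $V$ for $V|_{M_a}$. Consider the map $g\mapsto V\otimes\cP_g$ from $P_a$ to the moduli space of simple sheaves. Taking determinants shows that it has finite fibers. By Lemma~\ref{lem:V}(3), the tangent spaces along its image have dimension at most $d$. So this orbit is open in the moduli space. The elements $x\in P_a$ for which $t_x^*V$ lies in the orbit form an open subgroup, which must be all of $P_a$. Thus for every $x$ there is a $g$ such that
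\begin{equation}\label{homog}
t_x^*V\simeq V\otimes\cP_g.
\end{equation}
By Lemma~\ref{lem:V}(2), taking determinants shows that $x-pg$ lies in a fixed finite subgroup. Hence every $g\in P_a$ occurs in \eqref{homog}.

If $M_a$ is smooth, this says that $V$ is semi-homogeneous of slope $\Theta/p$. A semi-homogeneous bundle of ample slope is filtered by direct images of ample line bundles under isogenies \cite{Mu1}. So it has no higher cohomology.

Now let $a$ be nodal and $m\in\Sigma_a$. On a ruling, $V$ has positive degree. By Lemma~\ref{lem:V}(4), the degrees of its summands differ by at most one, so they are all nonnegative. By Lemma~\ref{lem:ruling}(1), the complex $\mathcal G=R\rho_*(\nu^*V\otimes\mathcal N_m)$ is then a vector bundle on $\Sigma_a$. The line bundle $\nu^*\cP_g$ is the pullback of $t_g^*\Theta\otimes\Theta^{-1}$ from $\Sigma_a$. So \eqref{homog} shows that $\mathcal G$ is semi-homogeneous of slope $\Theta|_{\Sigma_a}/p$. This proves the vanishing for $m\in\Sigma_a$.

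The set of $m$ for which the vanishing holds is open, so it meets $P_a$. By \eqref{mult} and \eqref{homog} it is $P_a$-invariant. Hence it is all of $M_a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:charp}]
Let $r$ be the Euler characteristic of $\Theta$ on the generic fiber. The kernel of this polarization is $\Gamma$, so $|\Gamma|=r^2$. By Lemma~\ref{lem:IT}, the complex
$$\widehat V=Rp_{2*}(\cP\otimes p_1^*V)$$
is a vector bundle over an open set $A''\subset A'$ whose complement has codimension at least two. We may assume that $A''$ lies over $A^1$. On the generic fiber $\mathrm{ch}(V)\equiv p^de^{\Theta/p}$, and so $\mathrm{ch}(\widehat V)\equiv re^{-p\Theta}$.

We next decompose $\widehat V$. By Lemma~\ref{lem:V}(1), for $\gamma\in\Gamma$ we have $t_\gamma^*V\simeq V\otimes\mathcal N_\gamma$, where the line bundles $\mathcal N_\gamma$ form a cocycle. Taking determinants shows that they are $p^d$-torsion on the generic fiber. There they are translation invariant, so the cocycle is a homomorphism. It is trivial because $p\nmid|\Gamma|$. After shrinking $A'$, we get $t_\gamma^*V\simeq V$.

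These isomorphisms define a central extension of $\Gamma$, with commutator pairing $e_V$. Let $e_\Theta$ be the commutator pairing of the theta group of $\Theta$, which is nondegenerate. Taking determinants gives $e_V^{p^d}=e_\Theta^{p^{d-1}}$, so $e_V$ is also nondegenerate. After an \'etale base change, the corresponding twisted group algebra is therefore a matrix algebra of size $r$. It acts on $\widehat V$, because $\cP$ is $\Gamma$-equivariant in the first variable. Since $\widehat V$ has rank $r$, we obtain
$$\widehat V\simeq(\cL^{-1})^{\oplus r}$$
for a line bundle $\cL$ with $\cL\equiv\Theta^p$ on the generic fiber. This line bundle extends to the regular scheme $M_{A'}$. The numerical equivalence holds on all fibers, because $\mathrm{Pic}^\tau$ is open and closed \cite{Kl}.

The formula for $\cK$ shows that, locally on $A''$,
$$Rp_{1*}(\cP^*\otimes p_2^*\widehat V)[d]\simeq\bigoplus_{\gamma\in\Gamma}t_\gamma^*V.$$
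Globally the summands are twisted by line bundles from the base, which are trivial after shrinking $A'$. Dualizing, we obtain over $A''$ an isomorphism
$$p_{1*}(\cP\otimes p_2^*\cL)^{\oplus r}\simeq\bigoplus_{\gamma\in\Gamma}t_\gamma^*V^*.$$
The left side is reflexive on $M_{A'}$, because $\cP$ is reflexive and $p_1$ is flat. The right side is locally free on $M_{A'}$. So the isomorphism extends over $A'$, and the proposition follows.
\end{proof}

\begin{thebibliography}{SGA2}
\bibitem[AHR]{AHR} J. Alper, J. Hall, D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).
\bibitem[Ar1]{Ar1} D. Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. 18 (2011).
\bibitem[Ar2]{Ar2} D. Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. 22 (2013).
\bibitem[AF]{AF} D. Arinkin, R. Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. 165 (2016).
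\bibitem[BB]{BB} R. Bezrukavnikov, A. Braverman, \emph{Geometric Langlands correspondence for $D$-modules in prime characteristic: the $GL(n)$ case}, Pure Appl. Math. Q. 3 (2007).
\bibitem[BFG]{BFG} R. Bezrukavnikov, M. Finkelberg, V. Ginzburg, \emph{Cherednik algebras and Hilbert schemes in characteristic $p$}, Represent. Theory 10 (2006).
\bibitem[BK]{BK} R. Bezrukavnikov, D. Kaledin, \emph{McKay equivalence for symplectic resolutions of quotient singularities}, Proc. Steklov Inst. Math. 246 (2004).
\bibitem[CZ1]{CZ1} T.-H. Chen, X. Zhu, \emph{Non-abelian Hodge theory for algebraic curves in characteristic $p$}, Geom. Funct. Anal. 25 (2015).
\bibitem[CZ2]{CZ2} T.-H. Chen, X. Zhu, \emph{Geometric Langlands in prime characteristic}, Compos. Math. 153 (2017).
\bibitem[Chi]{Chi} J. Chi, \emph{Geometry of Kottwitz--Viehmann varieties}, J. Inst. Math. Jussieu 21 (2022).
\bibitem[DG]{DG} R. Donagi, D. Gaitsgory, \emph{The gerbe of Higgs bundles}, Transform. Groups 7 (2002).
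\bibitem[DP]{DP} R. Donagi, T. Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. 189 (2012).
\bibitem[EP]{EP} C. Elliott, V. Pestun, \emph{Multiplicative Hitchin systems and supersymmetric gauge theory}, Selecta Math. 25 (2019).
\bibitem[Fa]{Fa} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).
\bibitem[FHR]{FHR} E. Franco, R. Hanson, J. Ruano, \emph{Fourier--Mukai transform for fine compactified Prym varieties}, arXiv:2206.12349.
\bibitem[FGL]{FGL} D. Fr\u a\c til\u a, S. Gunningham, P. Li, \emph{The Jordan--Chevalley decomposition for $G$-bundles on elliptic curves}, arXiv:2007.03229.
\bibitem[FN]{FN} E. Frenkel, B. C. Ng\^o, \emph{Geometrization of trace formulas}, Bull. Math. Sci. 1 (2011).
\bibitem[Ga]{Ga} G. Gallego, \emph{Multiplicative Hitchin fibrations and Langlands duality}, arXiv:2509.14364.
\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz, R. MacPherson, \emph{Codimensions of root valuation strata}, Pure Appl. Math. Q. 5 (2009).
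\bibitem[HR]{HR} J. Hall, D. Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory 13 (2019).
\bibitem[Hi]{Hi} N. Hitchin, \emph{Flat connections and geometric quantization}, Comm. Math. Phys. 131 (1990).
\bibitem[HM]{HM} J. Hurtubise, E. Markman, \emph{Elliptic Sklyanin integrable systems for arbitrary reductive groups}, Adv. Theor. Math. Phys. 6 (2002).
\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \emph{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988).
\bibitem[Kl]{Kl} S. Kleiman, \emph{The Picard scheme}, in Fundamental Algebraic Geometry, AMS, 2005.
\bibitem[La]{La} A. Larsen, \emph{Fourier duality on compactified Prym fibrations}, arXiv:2609.31604.
\bibitem[Li]{Li} M. Li, \emph{The Poincar\'e line bundle and autoduality of Hitchin fibers}, arXiv preprint, 2020.
\bibitem[LN]{LN} P. Li, D. Nadler, \emph{Uniformization of semistable bundles on elliptic curves}, arXiv:1510.08762.
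\bibitem[Mu1]{Mu1} S. Mukai, \emph{Semi-homogeneous vector bundles on an abelian variety}, J. Math. Kyoto Univ. 18 (1978).
\bibitem[Mu2]{Mu2} S. Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).
\bibitem[Ng]{Ng} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.
\bibitem[To]{To} Y. Toda, \emph{The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus}, arXiv:2606.28878.
\bibitem[Yu]{Yu} H. Yu, \emph{Autoduality of compactified Pryms for \'etale double covers of curves with planar singularities}, arXiv:2605.29432.
\end{thebibliography}

\end{document}
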